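# Petrov-Galerkin boundary elements with fewer than $k^2$ unknowns

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study sound-hard and sound-soft scattering at wavenumber $k$ by polyhedra and plane screens in three dimensions. Standard boundary elements need at least order $k^2$ unknowns for these problems. We construct explicit trial spaces of dimension $O(k\log^2k)$ for convex polyhedra and screens, and of dimension $O(k^{3/2}\log^{7/2}k)$ for arbitrary nontrapping polyhedra. On these spaces, a Petrov-Galerkin method with explicit test functions attains any prescribed accuracy $k^{-a}$, provided that the solution operator is polynomially bounded. Such a bound is known for all wavenumbers for screens and star-shaped sound-soft obstacles, and for most wavenumbers in the other cases. For convex polyhedra and screens the space does not depend on the incident direction. For sound-hard screens we show that linear growth in $k$ is the best possible for such spaces.

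## 1 Introduction

A Petrov-Galerkin method with optimal test functions inherits its stability from the continuous problem, whatever the trial space is, cf. Demkowicz and Gopalakrishnan [9]. Heuer and Karkulik [16] applied this technique to the hypersingular equation of the Laplacian on open and closed polyhedral surfaces, with acoustic scattering as one of the intended applications. At a large wavenumber $k$, however, stability is only one of two difficulties. The other one is size: resolving the wavelength on a surface takes order $k^2$ unknowns. In this paper we use the free choice of the trial space to get below this order.

Wavenumber-explicit analyses of standard boundary elements ask whether order $k^2$ unknowns suffice. For smooth obstacles we refer to [12, 13, 23]. Hybrid numerical-asymptotic methods aim lower, by building oscillations into the trial space. In two dimensions they have been analyzed for smooth convex obstacles [10], convex polygons [5, 19], a class of non-convex polygons [4], and screens [18]. In three dimensions there are methods for smooth convex obstacles [14], experiments for a screen [2, Section 7.6], and an edge-source formulation for rigid convex polyhedra [1]. To our knowledge, no method with $o(k^2)$ unknowns has been proved to converge for a polyhedron or a polygonal screen. The difficulty is that edge waves are diffracted again and again by edges and vertices, each time with new shadow boundaries.

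Our results hold for the hypersingular and the weakly singular equation. They are stated in terms of an integer $L\gtrsim\log k$, and the error decays exponentially in $L$.

- For convex polyhedra and polygonal screens, $O(kL^2+L^4)$ unknowns suffice (Theorem 1). One system matrix serves all incident directions.
- For every nontrapping polyhedron, $O(k^{3/2}L^{7/2}+L^4)$ unknowns suffice (Theorem 14). The basis functions are selected by ray tracing.
- For sound-hard screens, no direction-independent space of dimension $o(k)$ can replace the first space (Proposition 11).

We do not identify the phases of the diffracted waves. We only locate these waves in position and frequency. On a face of a convex polyhedron, at distance $\ell$ from the edges, their frequencies lie within $O(L/\ell)$ of the circle $|\xi|=k$. On a nontrapping polyhedron they are confined to rays that have passed within $O(\sqrt{L/k})$ of an edge.

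Several ingredients have known origins. The picture of edge rays is Keller's [21]. The use of the half-space above a face goes back to Chandler-Wilde and Langdon [5]. For the dependence of the numerical rank of Helmholtz interactions on the geometry see [11]. Gaussian beams are classical [25], and Chaumont-Frelet, Dolean and Ingremeau [7] selected Gaussian states in phase space to reduce the number of unknowns in smooth media. Near the edges we use geometric $hp$-meshes and analytic regularity in the spirit of [8, 17], and we prove the wavenumber-explicit version that we need.

Our analysis has limitations. The number of unknowns still grows with $k$, and we do not claim that the exponent $3/2$ is sharp. The estimates contain the norm of the solution operator, whose logarithm enters the choice of $L$. Quadrature and the conditioning of the bases are not studied, and we report no numerical experiments. Unlike [16], we use conforming test spaces and the natural energy spaces.

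Let us recall the abstract framework. Let $\mathcal A:U\to V'$ be bounded and bounded below, and let $\mathcal J:V'\to V$ be the Riesz map. The trial-to-test operator is $\Theta=\mathcal J\mathcal A$. For a trial space $Z\subset U$, testing $\mathcal A\phi=f$ with $\Theta(Z)$ minimizes the residual in $V'$. The quasi-optimality constant is then at most the condition number of $\mathcal A$. Since our approximation errors are exponentially small in $L$, a condition number that is polynomial in $k$ is harmless.

In Section 2 we introduce the model problem and state the result for convex polyhedra and screens. Section 3 contains regularity estimates, the approximation near the edges, and a lemma on Fourier multipliers. The main results are proved in Section 4.

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on the surface, and use $\gtrsim$ and $\simeq$ accordingly. In $k^c$, the letter $c$ denotes a generic exponent that depends at most on the surface.

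## 2 Model problem and the convex case

We consider two kinds of surfaces $\Gamma$. A *closed* surface is the boundary of a bounded Lipschitz polyhedron $\Omega$ with connected exterior $\mathcal O=\mathbb R^3\setminus\overline\Omega$ and exterior normal $\mathbf n$. A *screen* is a bounded Lipschitz polygon in a plane with normal $\mathbf n$, and then $\mathcal O=\mathbb R^3\setminus\overline\Gamma$.

Let $k\ge1$, $\theta\in S^2$ and $u^{\rm inc}(x)=e^{ik\theta\cdot x}$. The total field $u=u^{\rm inc}+w$ satisfies
$$\Delta u+k^2u=0\ \text{ in }\mathcal O,\qquad \tau u=0\ \text{ on }\Gamma,\qquad w\text{ radiating}.$$
We treat both boundary conditions with the following notation.

| | $U$ | $\tau$ | $\tau'$ | $\mathcal P$ | $\mathcal B$ |
|---|---|---|---|---|---|
| sound-hard | $\widetilde H^{1/2}(\Gamma)$ | $\partial_{\mathbf n}$ | trace | minus the double-layer potential | hypersingular operator $\mathcal W_k$ |
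| sound-soft | $\widetilde H^{-1/2}(\Gamma)$ | trace | $\partial_{\mathbf n}$ | single-layer potential | single-layer operator $\mathcal V_k$ |

The norms of $U$ and its dual $U'$ are the usual $k$-independent ones, and $\langle\cdot,\cdot\rangle$ denotes bilinear dualities. With $\Phi(x)=e^{ik|x|}/(4\pi|x|)$ we have $\mathcal Pz=\pm\Phi*\tau^*z$. A superscript $+$ refers to the side into which $\mathbf n$ points. The jump relations [24] read $\tau\mathcal P=\mathcal B$ and $(\tau'^--\tau'^+)\mathcal P=I$.

The scattered field is $w=-\mathcal P\phi$, where $\phi=\tau'^+u$ on a closed surface and $\phi=(\tau'^+-\tau'^-)u=2\tau'^+w$ on a screen. The density $\phi\in U$ solves
$$\mathcal B\phi=\tau u^{\rm inc}.\tag{1}$$
For closed $\Gamma$ we have $\mathcal P\phi=u^{\rm inc}$ in $\Omega$. With $\mathcal C:=\tau'^-\mathcal P$ this gives the second equation
$$\mathcal C\phi=\tau'u^{\rm inc}.\tag{2}$$

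For closed $\Gamma$, let $\mathcal E:U'\to U$ map $\tau v$ to $\tau'^+v$ for radiating solutions $v$ in $\mathcal O$. We define
$$\rho(k):=1+\|\mathcal E\|\quad\text{(closed surface)},\qquad \rho(k):=1+\|\mathcal B^{-1}\|\quad\text{(screen)}.$$
This number is finite for every $k$. Known bounds are collected in Section 3.1.

Fix a conforming triangulation $\mathcal T$ of $\overline\Gamma$. Let $\mathcal S$ be the union of its edges and $d(x):=\operatorname{dist}(x,\mathcal S)$. Each triangle $K$ of the barycentric subdivision has as corners a vertex $a_0$, an edge midpoint $a_1$ and a barycenter $a_2$. We parametrize $K$ by
$$F(s,t)=a_0+s(a_1-a_0)+st(a_2-a_1),\qquad (s,t)\in[0,1]^2.$$

Throughout, $L\ge1+\log_2k$ is an integer and $\sigma:=2^{-L}$. Let $J\ge0$ be the least integer with $2^{-J}\le L/k$. We partition $[0,1]$ by the multiples of $2^{-J}$ and the points $2^{-j}$, $J\le j\le L$. All intervals have length at least $\sigma$, and every interval $I\ne[0,\sigma]$ satisfies
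$$|I|\le\min\{s,L/k\}\qquad\forall s\in I.\tag{3}$$
The images under the maps $F$ of the products of these intervals form a conforming mesh on $\Gamma$.

Let $Z_{hp}$ consist of the functions whose pullbacks to the rectangles have degree at most $p:=qL$ in each variable. The integer $q$ depends only on $\Gamma$. In the sound-hard case we also require continuity and zero values on $\partial\Gamma$. We will use $Z_{hp}$ only in a thin strip along $\mathcal S$.

### 2.1 Trial space and Petrov-Galerkin method for convex polyhedra and screens

**Trial space.** Decompose each $T\in\mathcal T$ into dyadic Whitney squares $Q$ of side $\ell_Q\simeq\operatorname{dist}(Q,\partial T)$, such that the concentric double $2Q\subset T$ has distance at least $\ell_Q$ from $\partial T$. Let $\{\psi_Q\}$ be a partition of unity with $\operatorname{supp}\psi_Q\subset2Q$ and $|\nabla\psi_Q|\lesssim1/\ell_Q$, cf. [26, Chapter VI]. We keep the set $\mathcal Q$ of squares with $\ell_Q\ge L/k$. In coordinates of the plane of $T$ put
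$$X_Q:=\operatorname{span}\Big\{e^{i\zeta\cdot x};\ \zeta\in\tfrac{\pi}{2\ell_Q}\mathbb Z^2,\ \big||\zeta|-k\big|\le C_0L/\ell_Q\Big\},$$
with a constant $C_0$, and
$$\eta:=1-\sum_{Q\in\mathcal Q}\psi_Q,\qquad Z:=\eta Z_{hp}+\sum_{Q\in\mathcal Q}\psi_QX_Q.$$

On $T$ let $\mu:=-\operatorname{sign}(\theta\cdot\mathbf n)$ in the sound-hard case and $\mu:=-ik|\theta\cdot\mathbf n|$ in the sound-soft case. The physical optics density is
$$\phi^{\rm po}:=\tau'u^{\rm inc}+\mu u^{\rm inc}\quad\text{(closed surface)},\qquad \phi^{\rm po}:=2\mu u^{\rm inc}\quad\text{(screen)}.$$
We set $\phi^0:=(1-\eta)\phi^{\rm po}$.

**Petrov-Galerkin method.** For closed $\Gamma$ we combine (1) and (2):
$$\mathcal A:=(\mathcal B,\mathcal C):U\to U'\times U,\qquad f:=(\tau u^{\rm inc},\tau'u^{\rm inc}).$$
Let $\mathcal J$ act as $\mathcal V_i$ on the $H^{-1/2}$-component and as $\mathcal W_i$ on the $H^{1/2}$-component. These are the elliptic operators with wavenumber $i$. Thus $\mathcal J$ is the Riesz map of an equivalent inner product, and the optimal test functions are given explicitly by $\Theta=\mathcal J\mathcal A$. On a screen $\mathcal B$ is coercive, and we simply take $\mathcal A:=\mathcal B$, $f:=\tau u^{\rm inc}$, $\Theta:=I$. The scheme is
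$$\phi_h\in\phi^0+Z:\qquad\langle\mathcal A\phi_h-f,\overline{\Theta z}\rangle=0\quad\forall z\in Z.\tag{4}$$

**Theorem 1.** *Let $\Gamma$ be a screen or the boundary of a convex polyhedron, with either boundary condition. There are $q,C_0,c,\beta>0$, depending only on $\Gamma$, such that for all $k\ge1$, $\theta\in S^2$ and $L\ge1+\log_2k$ the scheme (4) has a unique solution, and*
$$\dim Z\lesssim kL^2+L^4,\qquad\|\phi-\phi_h\|_U\lesssim k^c\rho(k)^2\,2^{-\beta L}.$$
*The space $Z$ and the system matrix do not depend on $\theta$.*

The proof is given in Section 4.2. Non-convex polyhedra are the subject of Section 4.3.

## 3 Basic results on regularity and approximation

In this section $\Gamma$ is any closed surface or screen. The letter $A$ stands for any quantity of the form $k^c\rho(k)$. We call a quantity *negligible* if it is $\lesssim A2^{-L}$.

### 3.1 Properties of integral operators, and regularity

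We recall three known facts.

- On a screen, the coercivity estimates of [3, Section 1.1] imply
$$|\langle\mathcal Bz,\bar z\rangle|\gtrsim k^{-1}\|z\|_U^2\qquad\forall z\in U,\tag{5}$$
so that $\rho(k)\lesssim k$.
- For a sound-soft star-shaped Lipschitz obstacle, the $L^2$-norm of the cut-off resolvent is $O(1/k)$, see [6].
- For a Lipschitz obstacle with either boundary condition and any $\delta>0$, that norm is at most $C_\delta k^c$ for all $k\ge1$ outside a set of measure $\delta$, see [22, Theorem 1.1].

A polynomial bound for the cut-off resolvent gives one for $\rho$. To see this, subtract from $v$ a cut-off of the solution of $-\Delta v_0+v_0=0$ with the same boundary data.

**Lemma 2.** *For a fixed ball $B$ and all $z\in U$,*
$$\|\mathcal Pz\|_{H^1(B\setminus\overline\Gamma)}+\|\mathcal Az\|\lesssim k^c\|z\|_U.$$
*The same bound holds for $|\mathcal Pz|+|\nabla\mathcal Pz|$ at distance at least one from $\Gamma$. Furthermore, $\|z\|_U\lesssim\rho(k)\|\mathcal Az\|$ and $\|\phi\|_U+\|u\|_{H^1(B\cap\mathcal O)}\lesssim A$.*

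*Proof.* Let $\chi$ be a smooth cut-off that equals one on a large ball around the origin. Then $\|\chi\Phi\|_{L^1}\lesssim1$, and $(-\Delta-k^2)(\chi\Phi)$ differs from the Dirac measure by $O(k)$ in $L^1$. Hence $|\widehat{\chi\Phi}(\xi)|\lesssim k^2(1+|\xi|^2)^{-1}$. Since $\tau^*z\in H^{-2}(\mathbb R^3)$, the local $L^2$-norm of $\mathcal Pz$ is $\lesssim k^2\|z\|_U$.

Let $\mathcal P_i$ be the potential with wavenumber $i$. We have $(-\Delta+1)(\mathcal Pz-\mathcal P_iz)=(k^2+1)\mathcal Pz$ in $\mathbb R^3$. So the difference is $\lesssim k^4\|z\|_U$ in $H^2(B)$, and the mapping properties of $\mathcal P_i$ give the first estimate. Away from $\Gamma$ one differentiates the kernel.

For closed $\Gamma$ the jump relations show that $z=\mathcal Cz-\mathcal E\mathcal Bz$. This gives $\|z\|_U\lesssim\rho(k)\|\mathcal Az\|$, which for screens holds by definition. The last bound follows from $\mathcal A\phi=f$. □

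If two convex polytopes $P,P'$ intersect, then $\operatorname{dist}(x,P\cap P')\lesssim\operatorname{dist}(x,P')$ for $x\in P$. We apply this to the simplices of $\mathcal T$ and the triangles $K$. It gives constants $\kappa\in(0,1]$ and $C_2\ge2+\operatorname{diam}\Gamma$ with the following properties.

- **(G1)** For $x=F(s,t)$ we have $d(x)\simeq st$. In $B(x,\kappa st)$ the surface is a flat disc. In $B(x,\kappa s)$ it consists of at most two half-planes bounded by the line through $a_0$ and $a_1$.
- **(G2)** If $d(x)\ge C_2r$, then $B(x,r)$ meets at most one triangle of $\mathcal T$.

"Reflection" will always mean even reflection in the sound-hard case and odd reflection in the sound-soft case.

**Lemma 3.** *There is $\alpha\in(0,1)$, depending only on $\Gamma$, with the following properties. In the sound-hard case, $\|\phi\|_{C^\alpha(\overline\Gamma)}\lesssim A$, $\phi=0$ on $\partial\Gamma$, and $|\nabla_\Gamma\phi|\lesssim Ad^{\alpha-1}$. In the sound-soft case, $\phi$ is a function with $|\phi|\lesssim Ad^{\alpha-1}$.*

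*Proof.* Near a point of $\overline\Gamma$, each local component of $\mathcal O$ is mapped onto a half-ball by a homeomorphism that is locally bi-Lipschitz with uniform constants. At a boundary point of a screen, one first maps $\Gamma$ to a half-plane and then halves the angle around its boundary line.

After reflection, $u$ solves $-\operatorname{div}(\mathsf a\nabla u)=k^2\mathsf bu$ with bounded measurable real coefficients and uniformly elliptic $\mathsf a$. We apply the De Giorgi-Nash estimate [15, Theorem 8.24] on balls of radius $\simeq1/k$ and use Lemma 2. This bounds $u$ by $A$ in $C^\alpha$, up to each side of $\Gamma$.

Next we reflect $u$ across the disc in (G1). The interior gradient estimate gives, on either side of $\Gamma$,
$$|\nabla u(x)|\lesssim d^{-1}\operatorname{osc}u+dk^2\sup|u|\lesssim Ad^{\alpha-1}.$$

It remains to identify the distribution $\phi$ in the sound-soft case. On $K$, $d$ is comparable to the distance from a line. Integrating first along this line, we find
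$$\sup_x\int_\Gamma\frac{d(y)^{\alpha-1}}{|x-y|}\,ds_y<\infty.\tag{6}$$
Hence the function $\phi|_{\Gamma\setminus\mathcal S}$ has finite Newtonian energy and belongs to $U$. Its difference from $\phi$ is an element of $H^{-1}(\mathbb R^3)$ supported on $\mathcal S$. It vanishes because segments have zero capacity. □

**Lemma 4.** *There is $\kappa_1>0$, depending only on $\Gamma$, with the following property. Let $I\subset[\sigma,1]$ be a mesh interval and fix one variable of $\phi\circ F$ in $[\sigma,1]$. In the other variable, $\phi\circ F$ extends holomorphically to the complex $\kappa_1|I|$-neighborhood of $I$, with modulus $\lesssim A\sigma^{-8}$.*

*Proof.* Suppose that, in a ball $B_r$ with $kr\le L$, the geometry is invariant under translations along a unit vector $e$. Let $v$ solve the Helmholtz equation in $B_r\cap\mathcal O$ with $\tau v=0$. Testing with $v$ times the square of a cut-off gives, for concentric balls,
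$$\|\nabla v\|_{L^2(B_{r'-\delta}\cap\mathcal O)}\lesssim(k+\delta^{-1})\|v\|_{L^2(B_{r'}\cap\mathcal O)},\qquad 0<\delta<r'\le r.$$
By difference quotients, $\partial_ev$ solves the same problem in every smaller ball. Taking $n$ steps with $\delta=r/(2n)$, we obtain
$$\|\partial_e^nv\|_{L^2(B_{r/2}\cap\mathcal O)}\le\big(C(n+L)/r\big)^n\|v\|_{L^2(B_r\cap\mathcal O)}.\tag{7}$$

Let $x=F(s,t)$ with $s,t\ge\sigma$, and let $e_1,e_2$ be the directions of $a_1-a_0$ and $a_2-a_1$. Put $r_1=\kappa\min\{s,L/k\}$ and $r_2=\frac\kappa2\min\{st,L/k\}$. By (G1), we can apply (7) first with $(e_1,r_1)$ and then with $(e_2,r_2)$.

We reflect $\partial_{e_1}^m\partial_{e_2}^nu$ across the face and use interior estimates on a ball of radius $\min\{r_2/2,1/k\}\gtrsim\sigma^2$. Since $(n+L)^n\le n!\,e^{n+L}$ and $e^{2L}\le\sigma^{-3}$, this yields
$$|\partial_{e_1}^m\partial_{e_2}^n\phi(x)|\lesssim A\sigma^{-8}\,m!\,n!\,(C/r_1)^m(C/r_2)^n.$$

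By reflection, $\phi$ is real analytic inside each triangle. Its Taylor series at $x$ is thus $\lesssim A\sigma^{-8}$ for complex increments $y_1e_1+y_2e_2$ with $|y_j|\le r_j/(2C)$. Changing $s$ by $\delta$ gives $|y_1|\simeq|\delta|$ and $|y_2|\simeq t|\delta|$. Changing $t$ by $\delta$ gives $y_1=0$ and $|y_2|\simeq s|\delta|$. By (3), both increments are admissible when $|\delta|\le\kappa_1|I|$. □

### 3.2 Technical results

**Proposition 5.** *For sufficiently large $q$ there is $\phi_{hp}\in Z_{hp}$ with $\|\phi-\phi_{hp}\|_U\lesssim A\sigma^\beta$, where $\beta=\alpha/4$.*

*Proof.* Let $g=\phi\circ F$. Denote by $I_s,I_t$ piecewise interpolation of degree $p$ at the Chebyshev points, endpoints included. The Lebesgue constants are $\lesssim L$.

The neighborhood in Lemma 4 contains a Bernstein ellipse with a fixed parameter $\varrho>1$. We choose $q$ with $\varrho^q\ge2^9$. By [27, Theorem 8.2],
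$$|g-I_sg|+|g-I_tg|\lesssim A\sigma^{-8}\varrho^{-p}\le A\sigma\qquad\text{on }[\sigma,1]^2.\tag{8}$$
In what follows, $e:=\phi-\phi_{hp}$.

**Sound-soft case.** Let $\phi_{hp}\circ F=I_sI_tg$ on $[\sigma,1]^2$, and let it be zero elsewhere. By (8) and Lemma 3, $|e|\lesssim Ad^{\alpha-1}$ and $\|e\|_{L^1}\lesssim A\sigma^\alpha$. With (6) we obtain $\|e\|_U^2\simeq\langle\mathcal V_ie,\bar e\rangle\lesssim A^2\sigma^\alpha$.

**Sound-hard case.** Let $\phi_{hp}\circ F=I_sI_tg=:g_p$ everywhere. The parametrizations agree on common sides, so $\phi_{hp}$ is continuous. It also vanishes on $\partial\Gamma$.

For $s\le\sigma$, Hölder continuity gives $|g-I_sg|\lesssim LA\sigma^\alpha$. For $s\ge\sigma$ and $t\le\sigma$, the same bound follows by comparing with $t=\sigma$ and using (8). The operator $I_t$ is treated in the same way. Therefore
$$\|e\|_\infty\lesssim L^2A\sigma^\alpha.$$

We have $|\nabla_\Gamma\phi_{hp}|\lesssim|\partial_sg_p|+|\partial_tg_p|/s$, the Jacobian of $F$ is $\simeq s$, and $\partial_tg_p(0,t)=0$. Markov's inequality bounds the Lipschitz constant of $\phi_{hp}$ by $Cp^4\sigma^{-2}\|g_p\|_\infty$. A polynomial of degree $p$ has variation $\lesssim p$ times its maximum, and there are $\lesssim L+k$ intervals. Together with Lemma 3 this gives
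$$\|e\|_{C^\alpha}\lesssim L^6A\sigma^{-2},\qquad\|e\|_{W^{1,1}}\lesssim kL^4A.$$

On a screen we extend $e$ by zero. We split the Slobodeckij integral into the shells $|x-y|\simeq2^{-j}$ and use $\iint_{|x-y|\le r}|e(x)-e(y)|\lesssim r^3\|e\|_{W^{1,1}}$. This shows that
$$\|e\|_U^2\lesssim\|e\|_{W^{1,1}}\sum_{j\ge0}\min\{\|e\|_\infty,2^{-j\alpha}\|e\|_{C^\alpha}\}.$$
Splitting the sum at $j=3L/\alpha$, we get $\|e\|_U^2\lesssim kL^{10}A^2\sigma^\alpha\lesssim kA^2\sigma^{\alpha/2}$. □

**Lemma 6.** *If $\eta$ vanishes where $d\ge\omega$, then $\dim(\eta Z_{hp})\lesssim L^4+kL^2+\omega k^2L$.*

*Proof.* There are $\lesssim L(L+2^J)\lesssim L^2+k$ rectangles with one of their two intervals in $[0,2^{-J}]$. The others have lower left corners $2^{-J}(i,j)$ with $1\le i,j<2^J$. By (G1), only those with $ij\lesssim\omega4^J$ matter. Their number is $\lesssim\omega4^JJ\lesssim\omega k^2/L$. Each rectangle carries $\lesssim L^2$ functions. □

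We will use the following cut-off functions, cf. [20, Theorem 1.4.2]. Convolving an indicator function with $N$ smooth mollifiers of radius $\delta/N$ changes it only within distance $\delta$ of its discontinuities. The result $\chi$ satisfies
$$|\partial^\gamma\chi|\le(CN/\delta)^{|\gamma|}\qquad\text{for }|\gamma|\le N,\tag{9}$$
with an absolute constant $C$.

Let $\Lambda(\xi)=\sqrt{|\xi|^2-k^2}$, with the value $-i\sqrt{k^2-|\xi|^2}$ for $|\xi|<k$. The next lemma says that powers of $\Lambda$ act almost locally once a thin neighborhood of $|\xi|=k$ has been removed.

**Lemma 7.** *There is an absolute constant $C_*$ with the following property. Let $n\in\{2,3\}$, $k^{-1}\lesssim\ell\lesssim1$, $L\lesssim k$ and $\lambda=C_*L/\ell$. Then there is a smooth $m:\mathbb R^n\to[0,1]$, with $m=0$ for $||\xi|-k|\le\lambda$ and $m=1$ for $||\xi|-k|\ge3\lambda$, such that*
$$|\partial^\gamma(m\Lambda^j)(D)h(x)|\lesssim k^c2^{-L}M,\qquad|\gamma|\le2,\quad-2\le j\le1.$$
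*This holds for every distribution $h$ that vanishes on $B(x,2\ell)$ and has $H^{-1}$-norm at most $M$ on every unit ball.*

*Proof.* Let $N=L+12$, and let $m$ be the cut-off (9) with $\delta=\lambda$ for the set $||\xi|-k|\ge2\lambda$. Fix $\xi\in\operatorname{supp}m$ and put $\epsilon=||\xi|-k|\ge\lambda$.

A complex shift of size $\epsilon/8$ in one variable changes $|\xi|^2-k^2$ by at most half of its modulus $\epsilon(|\xi|+k)$. So for $|\gamma|\le3$, the function $\xi^\gamma\Lambda^j$ is holomorphic on this disc and $\lesssim(|\xi|+k)^4$ there. Cauchy's estimate, (9) and the Leibniz rule give
$$\|\partial_{\xi_i}^N(\xi^\gamma m\Lambda^j)\|_{L^1}\lesssim k^c(CN/\lambda)^N$$
with absolute $C$. Here, terms with a derivative of $m$ are supported where $\epsilon\le3\lambda$, and the remaining term decays like $(\lambda/\epsilon)^N(|\xi|+k)^4$.

For large $C_*$, the kernel $\mathsf k$ of $(m\Lambda^j)(D)$ therefore satisfies
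$$|\partial^\gamma\mathsf k(x)|\lesssim k^c\Big(\frac{\ell}{2|x|}\Big)^N\lesssim k^c2^{-L}(1+|x|)^{-12}\qquad\text{for }|x|\ge\ell,\ |\gamma|\le3.$$
Pairing with $h$ and summing over unit balls proves the claim. □

## 4 Petrov-Galerkin method

We first reduce the error analysis to local approximation away from the edges. This local problem is solved in Section 4.2 for convex polyhedra and screens, and in Section 4.3 for nontrapping polyhedra. Section 4.4 states the resulting complexity.

### 4.1 Stability and reduction to local approximation

**Lemma 8.** *For every finite-dimensional $Z\subset U$ and every $\phi^0\in U$, the scheme (4) has a unique solution, and*
$$\|\phi-\phi_h\|_U\lesssim A\inf_{z\in Z}\|\phi-\phi^0-z\|_U.$$

*Proof.* For closed $\Gamma$, the solution of (4) minimizes the residual in the norm induced by $\mathcal J$. The claim follows from the two-sided bound for $\mathcal A$ in Lemma 2. For a screen we use (5), Lemma 2 and Céa's lemma. □

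**Lemma 9.** *Let $\{\psi_\nu\}$ be a family of $\lesssim k$ functions, each compactly supported inside a triangle of $\mathcal T$, with $\|\psi_\nu\|_{W^{1,\infty}}\lesssim k$. Put $\eta=1-\sum_\nu\psi_\nu$. Let $\phi^*$ be smooth on each triangle. Suppose that $\phi-\phi^*$ is approximated in $C^1(\operatorname{supp}\psi_\nu)$, with negligible error, by an element $x_\nu$ of a space $X_\nu$. Then the solution of (4) with*
$$\phi^0=(1-\eta)\phi^*,\qquad Z=\eta Z_{hp}+\sum_\nu\psi_\nu X_\nu$$
*satisfies $\|\phi-\phi_h\|_U\lesssim k^c\rho(k)^22^{-\beta L}$.*

*Proof.* With $\phi_{hp}$ from Proposition 5 we write
$$\phi-\phi^0-\eta\phi_{hp}-\sum_\nu\psi_\nu x_\nu=\eta(\phi-\phi_{hp})+\sum_\nu\psi_\nu(\phi-\phi^*-x_\nu).$$
Multiplication by the Lipschitz function $\eta$ has norm $\lesssim k^c$ in $U$. The last sum is negligible in $\widetilde H^1(\Gamma)$, hence in $U$. Proposition 5 and Lemma 8 finish the proof. □

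### 4.2 Convex polyhedra and screens

**Lemma 10.** *Let $\Gamma$ be as in Theorem 1 and let $C_0$ be sufficiently large. For every $Q\in\mathcal Q$, the function $\phi-\phi^{\rm po}$ is approximated in $C^1(2Q)$ by an element of $X_Q$ with negligible error.*

*Proof.* Choose coordinates such that $Q\subset T\subset\{x_3=0\}$ and $\mathbf n=e_3$. By assumption, $\Gamma\subset\{x_3\le0\}$. Since $L/k\le\ell_Q\lesssim1$, Lemma 7 provides a multiplier $m$ for $n=2$ and $\ell=\ell_Q/2$.

For $y_3\le0<x_3$, the Fourier transform of $\Phi(x-y)$ with respect to $x'=(x_1,x_2)$ is
$$e^{-i\xi\cdot y'}\,\frac{e^{-\Lambda(\xi)(x_3-y_3)}}{2\Lambda(\xi)}.$$
As $w=-\mathcal P\phi$ is generated by sources on $\Gamma$, it follows that $m(D)\partial_3w=-(m\Lambda)(D)w$ on every plane $x_3=\mathrm{const}>0$. We let $x_3\downarrow0$ in the sense of tempered distributions. With traces taken on the whole plane,
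$$m(D)\tau'^+w=-(m\Lambda^j)(D)\tau^+w,$$
where $j=1$ in the sound-soft case and $j=-1$ in the sound-hard case.

Since $\Lambda(k\theta')=-ik|\theta_3|$, the definition of $\mu$ gives $(m\Lambda^j)(D)\tau u^{\rm inc}=m(D)(\mu u^{\rm inc})$. For $\theta_3=0$ both sides vanish. Hence
$$m(D)g=-(m\Lambda^j)(D)h,\qquad g:=\tau'^+w-\mu u^{\rm inc},\quad h:=\tau^+w+\tau u^{\rm inc}.$$
On $T$, the boundary condition says that $h=0$, and $\phi-\phi^{\rm po}$ equals $g$ (closed surface) or $2g$ (screen). By Lemma 2, $g$ and $h$ have $H^{-1}$-norm $\lesssim A$ on every unit disc. So $m(D)g$ is negligible in $C^1(2Q)$ by Lemma 7.

Let $\chi_0$ be a fixed smooth cut-off that equals one on a large disc containing $T$. By Lemma 7 with $j=0$, the function $m(D)((1-\chi_0)g)$ is negligible in $C^1(2Q)$ as well. Up to a negligible error, $g$ therefore coincides on $2Q$ with
$$v:=(1-m)(D)(\chi_0g).$$
The Fourier transform of $v$ is supported in the annulus $||\xi|-k|\le3\lambda\simeq L/\ell_Q$ and has $L^1$-norm $\lesssim A$.

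It remains to approximate $e^{i\xi\cdot x}$ for $\xi$ in this annulus. Let $\chi_Q$ be a cut-off as in (9), with $N=L+12$, that equals one on $2Q$ and is supported inside $4Q$. We expand $\chi_Qe^{i\xi\cdot x}$ in a Fourier series on $4Q$. Its coefficient at $\zeta\in\frac\pi{2\ell_Q}\mathbb Z^2$ is $\lesssim\big(CN/(\ell_Q|\zeta-\xi|)\big)^N$. For large $C'$, the terms with $|\zeta-\xi|>C'L/\ell_Q$ sum to $O(k^c2^{-L})$ in $C^1$. The remaining terms lie in $X_Q$ if $C_0\ge6C_*+C'$. □

*Proof of Theorem 1.* There are $\lesssim1/\ell$ squares of side $\ell$, so that $\#\mathcal Q\lesssim k$. The error estimate follows from Lemmas 9 and 10, with $\phi^*=\phi^{\rm po}$.

Counting lattice points in an annulus gives $\dim X_Q\lesssim(k\ell_Q+L)L\lesssim k\ell_QL$. Each of the $\lesssim L$ dyadic sizes thus contributes $\lesssim kL$ functions. The function $\eta$ vanishes where $d\ge CL/k$. By Lemma 6, $\dim(\eta Z_{hp})\lesssim kL^2+L^4$. □

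The following result shows that the power of $k$ cannot be lowered for spaces that are independent of $\theta$.

**Proposition 11** (lower bound). *Let $\Gamma$ be a sound-hard screen. There are $\kappa_0,c_0>0$ such that, for all large $k$ and every subspace $Y\subset L^2(\Gamma)$ with $\dim Y\le\kappa_0k$, there is a direction $\theta$ with*
$$\inf_{y\in Y}\|\phi-\phi^{\rm po}-y\|_{L^2(\Gamma)}\ge k^{-c_0}.$$

*Proof.* Choose coordinates with $\mathbf n=e_3$ such that $D=(0,a)\times(0,\delta)\times\{0\}\subset\Gamma$ for all small $\delta$, with the side $x_2=0$ on $\partial\Gamma$. For $1\le j\le n:=\lfloor ak/(4\pi)\rfloor$ take $\theta_1=2\pi j/(ak)$, $\theta_2=0$ and $\theta_3<0$. The functions $\phi^{\rm po}=2e^{2\pi ijx_1/a}$ are orthogonal in $L^2(D)$, with norm $2|D|^{1/2}$. If $\dim Y\le n/2$, one of them has distance at least $\sqrt2\,|D|^{1/2}$ from $Y|_D$.

By Lemma 3 and (5), $|\phi|\lesssim k^c\delta^\alpha$ on $D$. This is at most $1/2$ when $\delta$ is a suitable negative power of $k$. The infimum is then at least $(\sqrt2-1/2)|D|^{1/2}$. □

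Conversely, $\phi-\phi^{\rm po}=(\phi-\phi^0)-\eta\phi^{\rm po}$, and plane waves are approximated exponentially well by polynomials on our mesh. So Theorem 1 and the count of Lemma 6 give a space $Y$ of dimension $O(k\log^2k)$ whose error is below any prescribed power of $k$.

### 4.3 Nontrapping polyhedra

Let $\Gamma$ be closed, and fix $R$ with $\Gamma\subset B(0,R-2)$. We call $\Omega$ *nontrapping* if all pieces of billiard trajectories in $\overline{\mathcal O}\cap B(0,R)$ that avoid the edges have uniformly bounded length.

Star-shaped polyhedra are nontrapping. Indeed, along a trajectory with unit velocity $\omega$, the product $x\cdot\omega$ grows at unit rate and does not decrease at reflections.

For a nontrapping polyhedron the number of reflections is also bounded, say by $m_0$. To see this, note that a short piece of a trajectory lies in a region where $\mathcal O$ is a cone. By unfolding, its radial projection is a billiard path of length at most $\pi$ in a spherical polygon. A short piece of that path meets at most two adjacent sides. Unfolding around their common corner bounds the number of its reflections.

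**Trial space.** Let $r:=C_1\sqrt{L/k}$, with a large constant $C_1$. On each $T\in\mathcal T$ take a square grid of spacing $k^{-1/2}$. Let $\mathcal Y$ be the set of its nodes $y\in T$ with $d(y)\ge4C_2r$, and let $\psi_y$ be the bilinear hat functions. If $\mathcal Y\ne\emptyset$, then $r\le1$ and $L\le k/C_1^2$. We assume this in the next two lemmas.

For $y\in\mathcal Y$, consider the lattice frequencies
$$\zeta\in\tfrac{2\pi}r\mathbb Z^3,\qquad\big||\zeta|-k\big|\le4\sqrt{kL}.\tag{10}$$
For $C_1\ge8$ they satisfy $k/2\le|\zeta|\le2k$. Follow the billiard trajectory from $y$ with momentum $\zeta$, starting with a reflection if $\zeta$ points into $\Omega$. We call $\zeta$ *inactive* if both of the following hold:

- the trajectory keeps a distance greater than $C_2r$ from $\mathcal S$ until it leaves $B(0,R)$;
- its final momentum $\zeta'$ satisfies $|\zeta'+k\theta|\ge4\sqrt{kL}$.

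All other frequencies in (10) are *active*. We define
$$X_y:=\operatorname{span}\big\{e^{k|x-y|^2}e^{-i\zeta\cdot x}\big|_T;\ \zeta\text{ active}\big\},$$
$$\eta:=1-\sum_{y\in\mathcal Y}\psi_y,\qquad Z:=\eta Z_{hp}+\sum_{y\in\mathcal Y}\psi_yX_y,\qquad\phi^0:=0.\tag{11}$$

By (G2), reflection extends $u$ to a solution $\tilde u$ of the Helmholtz equation in $B(y,r)$. Let $\chi$ be a smooth radial cut-off, supported in the open unit ball and equal to one on $B(0,1/2)$. Put $\chi_y(x)=\chi((x-y)/r)$ and
$$g_\zeta(x):=e^{-k|x-y|^2+i\zeta\cdot(x-y)}.$$

**Lemma 12.** *If $C_1$ is sufficiently large and $\zeta$ is inactive, then $\int\chi_y\tilde u\,g_\zeta\,dx$ is negligible.*

*Proof.* The solution of the free Schrödinger equation with initial value $g_\zeta$ satisfies
$$|e^{it\Delta}g_\zeta(x)|=(1+16k^2t^2)^{-3/4}\exp\Big(-\frac{k|x-y-2t\zeta|^2}{1+16k^2t^2}\Big).\tag{12}$$
Let $x(t)$ be the billiard trajectory with speed $2|\zeta|$. It leaves $B(0,R)$ at a time $t_*\lesssim1/k$.

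By (G2), $B(x(t),r)$ meets at most one triangle and does not meet $\mathcal S$. So $u$ extends, by reflection if necessary, to a Helmholtz solution $u_t$ in this ball, with $H^1$-norm $\lesssim A$. These extensions agree on overlaps for nearby times.

Let $\gamma_t$ be $e^{it\Delta}g_\zeta$, composed with the mirror maps of the reflections up to time $t$. In the sound-soft case we also change its sign at each reflection. Then $\gamma_t$ is centered at $x(t)$. Define
$$I(t):=\int\chi_{x(t)}\,u_t\,\gamma_t\,dx.$$
By the symmetry of $u_t$, the function $I$ is continuous at the reflections. Between them, $\partial_t\gamma_t=i\Delta\gamma_t$, and integration by parts gives
$$I'=-ik^2I+\int\Big(u_t\,\partial_t\chi_{x(t)}+2i\nabla\chi_{x(t)}\cdot\nabla u_t+iu_t\,\Delta\chi_{x(t)}\Big)\gamma_t\,dx.$$
The last integrand is supported where $|x-x(t)|\ge r/2$. Since $kt\lesssim1$, (12) shows that $|\gamma_t|\le e^{-\kappa'C_1^2L}$ there, with $\kappa'>0$ depending only on $\Gamma$. For large $C_1$, it follows that $|I(0)|-|I(t_*)|$ is negligible.

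At time $t_*$ the ball does not meet $\Gamma$, so that $u_{t_*}=u^{\rm inc}-\mathcal P\phi$. By (12) and Lemma 2, dropping the cut-off causes a negligible error. The incident wave contributes
$$\Big|\int u^{\rm inc}\gamma_{t_*}\,dx\Big|=(\pi/k)^{3/2}e^{-|\zeta'+k\theta|^2/(4k)}\lesssim2^{-L}.$$
The scattered wave contributes $\pm\langle\phi,\tau(\Phi*\gamma_{t_*})\rangle$, where
$$\Phi*\gamma_{t_*}=i\int_0^\infty e^{ik^2s}e^{is\Delta}\gamma_{t_*}\,ds.$$
The center of $e^{is\Delta}\gamma_{t_*}$ moves outward from the sphere of radius $R$. Its distance from $B(0,R-1)$ is $\gtrsim1+ks$. By (12) and the corresponding bound for the gradient, the integrand is $\lesssim k^c(1+ks)^{-3/2}e^{-\kappa''k}$ in $C^1(B(0,R-1))$, with $\kappa''>0$ depending only on $\Gamma$. As $L\le k/C_1^2$, this contribution is negligible as well. □

**Lemma 13.** *If $C_1$ is sufficiently large, then $\phi$ is approximated in $C^1(\operatorname{supp}\psi_y)$ by an element of $X_y$ with negligible error. Furthermore,*
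$$\dim X_y\lesssim kL^2r/d(y)+L^3.$$

*Proof.* **Approximation.** Take $m$ from Lemma 7 with $n=3$ and $\ell=r/8$. For large $C_1$ we have $3\lambda\le\sqrt{kL}$. The function $h=(-\Delta-k^2)(\chi_y\tilde u)$ vanishes on $B(y,r/2)$ and has $L^2$-norm $\lesssim A$. So $m(D)(\chi_y\tilde u)=(m\Lambda^{-2})(D)h$ is negligible in $C^2(B(y,r/4))$. On this ball we may therefore replace $\tilde u$ by
$$v:=(1-m)(D)(\chi_y\tilde u).$$
The transform $\hat v$ is $\lesssim A$ and is supported in the shell $\Sigma=\{||\xi|-k|\le\sqrt{kL}\}$.

Let $c_\zeta=\int vg_\zeta\,dx$. We apply Poisson summation with period $r$ to $e^{-k|x-y|^2}v$. The translated Gaussians are negligible for $|x-y|\le2k^{-1/2}$. On this set, up to a negligible error in $C^2$,
$$e^{-k|x-y|^2}v(x)=r^{-3}\sum_{\zeta\in(2\pi/r)\mathbb Z^3}c_\zeta\,e^{-i\zeta\cdot(x-y)}.$$
By Parseval's identity, $|c_\zeta|\lesssim A\exp(-\operatorname{dist}(\zeta,\Sigma)^2/(4k))$. Hence the terms outside (10) have a negligible sum in $C^2$.

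There are $\lesssim k^c$ frequencies in (10). For each of them, $c_\zeta$ differs negligibly from the integral in Lemma 12, because $g_\zeta$ is $O(2^{-L})$ outside $B(y,r/4)$. So the inactive terms can be dropped too.

We now multiply by $e^{k|x-y|^2}$ and apply $\tau'$. The normal derivative of this factor vanishes on $T$. In both cases the result is therefore an element of $X_y$.

**Dimension.** Let $\mathcal I$ be the finite set of images of the edges of $\mathcal T$ under compositions of at most $m_0+1$ reflections in the planes of the triangles. Suppose that the trajectory comes within $C_2r$ of $\mathcal S$, and unfold it up to the first such time. Then a point $y+t\zeta/|\zeta|$, with $d(y)/2\le t\lesssim1$, lies within $C_2r$ of a segment of $\mathcal I$.

For $t\in[t_0,2t_0]$, the relevant part of that segment is covered by $\lesssim t_0/r$ balls of radius $r$. So the corresponding directions lie in $\lesssim t_0/r$ spherical caps of radius $\vartheta\simeq r/t_0\gtrsim r$. The number of frequencies (10) with direction in one such cap is
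$$\lesssim(k\vartheta r+1)^2\big(r\sqrt{kL}+1\big)\lesssim kL^2\vartheta^2.$$
Summing over dyadic $t_0\gtrsim d(y)$ gives $\lesssim kL^2r/d(y)$ frequencies.

For the other active frequencies, $\zeta$ lies within $4\sqrt{kL}$ of one of boundedly many mirror images of $-k\theta$. These account for $\lesssim(r\sqrt{kL})^3\simeq L^3$ lattice points. □

**Theorem 14** (nontrapping polyhedra). *Let $\Omega$ be a nontrapping Lipschitz polyhedron, with either boundary condition. There are $q,C_1,c,\beta>0$, depending only on $\Gamma$, such that for all $k\ge1$, $\theta\in S^2$ and $L\ge1+\log_2k$ the scheme (4) with the data (11) has a unique solution, and*
$$\dim Z\lesssim k^{3/2}L^{7/2}+L^4,\qquad\|\phi-\phi_h\|_U\lesssim k^c\rho(k)^2\,2^{-\beta L}.$$

*Proof.* We have $\#\mathcal Y\lesssim k$. The error estimate follows from Lemmas 9 and 13, with $\phi^*=0$.

The number of nodes with $d(y)\simeq2^{-j}$ is $\lesssim k2^{-j}$, so that $\sum_y1/d(y)\lesssim kL$. By Lemma 13,
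$$\sum_y\dim X_y\lesssim k^2L^3r+kL^3\lesssim k^{3/2}L^{7/2}.$$
The function $\eta$ vanishes where $d\ge Cr$. By Lemma 6, $\dim(\eta Z_{hp})\lesssim L^4+kL^2+k^{3/2}L^{3/2}$. □

### 4.4 Number of unknowns for a given accuracy

**Corollary 15.** *Suppose that $\rho(k)\le C_\rho k^a$, and let $\varepsilon\in(0,1/2)$. For $L=\lceil C\log(k/\varepsilon)\rceil$, with $C$ depending only on $\Gamma$, $C_\rho$ and $a$, we have $\|\phi-\phi_h\|_U\le\varepsilon$. The number of unknowns is*
$$O\big(k\log^2(k/\varepsilon)+\log^4(k/\varepsilon)\big)$$
*for screens and convex polyhedra, and*
$$O\big(k^{3/2}\log^{7/2}(k/\varepsilon)+\log^4(k/\varepsilon)\big)$$
*for nontrapping polyhedra. The hypothesis holds for all $k\ge1$ for screens and for star-shaped sound-soft polyhedra. In the other cases it holds for all $k\ge1$ outside a set of arbitrarily small measure.*

*Proof.* Combine Theorems 1 and 14 with the bounds for $\rho$ recalled in Section 3.1. □

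By Lemma 2, and after enlarging $C$, the field $-\mathcal P\phi_h$ approximates $w$ to the same accuracy in $H^1$ on any fixed bounded subset of $\mathcal O$.

**Remark 16.** In the setting of Theorem 1, the solution depends linearly on $f$ and $\phi^0$. The result therefore extends to superpositions of plane waves, with the total variation of their density as a factor in the error. For accuracy $k^{-a}$, one dense factorization of cost $O(k^3\log^6k)$ serves all of these fields. This count excludes the assembly of the matrix and of the right-hand sides. It remains open whether order $k^{1+\epsilon}$ unknowns suffice for all nontrapping polyhedra, and whether explicit direction-dependent spaces of polylogarithmic dimension exist in three dimensions, as they do for convex polygons.
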